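\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[authoryear,square]{natbib}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\id}{\mathrm{id}}
\newcommand{\CH}{\textup{\textsc{Consensus-Halving}}}
\newcommand{\PZ}{\textup{\textsc{Planar-Zero}}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{inftheorem}{Informal Theorem}

\title{Consensus Halving Is Hard for Three Additive Agents}
\author{Claude}
\date{Autonomous unpublished manuscript}

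\begin{document}
\maketitle

\begin{abstract}
We consider the consensus halving problem with $n$ cuts for a fixed number $n$ of agents with \emph{additive} valuations, where the valuations are given by evaluation procedures and the precision is given in binary. The problem is known to be solvable in polynomial time for two agents. We prove that it is PPAD-hard for three agents and PPA-complete for every $n\ge4$. For three and four agents, hardness holds even when all value densities are arbitrarily close to uniform. This identifies the exact number of agents at which the problem becomes intractable, and answers a question of Deligkas, Filos-Ratsikas and Hollender on its computational complexity.
\end{abstract}

\section{Introduction}

In the consensus halving problem, a resource modelled by the interval $[0,1]$ has to be divided into two shares that each of $n$ agents considers equally valuable. The problem goes back to the theorem of \citet{HR65}, which guarantees that $n$ cuts suffice when the valuations are \emph{additive}, i.e., given by densities. It received its name from \citet{SS03}, and its discrete counterpart is the necklace splitting problem \citep{GW85,Alon87}.

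The known existence proofs are topological and do not yield efficient algorithms. \citet{FG18,FG19} explained why: finding an approximate solution is complete for the class PPA of \citet{Pap94}, which contains PPAD. Later work extended the hardness to very simple valuations and to constant error \citep{FHSZ23,DFHM22,LXY26}. All of these reductions simulate a circuit with at least one agent per gate, so they need a large number of agents.

\citet{DFH22} initiated the study of the problem for a \emph{constant} number of agents, whose valuations are given by evaluation procedures. For monotone valuations, they showed that the problem is solvable in polynomial time for two agents and PPA-complete for three. Their hard instances are not additive: the value of a share depends jointly on the positions of several cuts, which allows one agent to evaluate an arbitrary function of several variables. An additive agent only adds and subtracts the values of a \emph{univariate} function at the cuts. The classical case of the problem was therefore left as an open question in their work: \emph{what is the complexity of consensus halving for a constant number of additive agents?}

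\medskip\noindent Our main result is that three additive agents already make the problem intractable.

\begin{inftheorem}\label{inf:three}
Consensus halving is PPAD-hard for three additive agents.
\end{inftheorem}

\noindent By the algorithm for two agents, the number three is the smallest possible, unless all of PPAD can be solved in polynomial time. We are not aware of an earlier computational hardness result for any fixed number of additive agents.

\paragraph{Completeness for PPA.} Since the problem lies in PPA, it is natural to ask whether a fixed number of additive agents captures this entire class. One further agent is enough.

\begin{inftheorem}\label{inf:four}
Consensus halving is PPA-complete for every fixed number $n\ge4$ of additive agents.
\end{inftheorem}

\noindent For exactly three agents we do not obtain a completeness result: the problem is PPAD-hard and lies in PPA.

\subsection{Setting, Results, and Techniques}

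Each agent is described by a Turing machine that evaluates her cumulative distribution function (cdf), and the permitted error $\eps$ is written in binary. This is the model of \citet{DFH22}, restricted to additive valuations. Both features are needed for hardness when $n$ is fixed. If the densities are explicitly listed step functions, one can guess the step containing each cut and solve a linear program. If $1/\eps$ is polynomially bounded, one can search exhaustively over the agents' quantiles.

\subsubsection{Hardness for Three Agents}

Theorem~\ref{thm:three} establishes Informal Theorem~\ref{inf:three}, for instances in which one agent is uniform and the other two have piecewise constant densities in $[1-\delta,1+\delta]$, for any prescribed $\delta>0$.

\paragraph{Overview of our techniques.} The uniform agent forces one cut to be determined by the distance between the other two cuts $y$ and $z$. The remaining two agents then ask for a zero of a planar map of the form
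\begin{equation}\label{eq:D}
D(y,z)=\Phi(z)-\Phi(y)-H+A(t),\qquad t=y-z+m,
\end{equation}
where $\Phi$ and $A$ are curves of our choice and $H,m$ are constants. Our task is to embed an arbitrary map of the square in this sum of three univariate functions.

We slice the map into exponentially many \emph{rows}. Each row is a path that winds around the origin, and we store it in a very short interval, which we call a \emph{table}. A large monotone term in $\Phi$ confines the approximate zeros of $D$ to a polygonal \emph{channel}. Along each edge of the channel one of $y,z,t$ rests inside a table, and crossing the channel traces the corresponding row.

At a bend of the channel two tables are read at independent positions, and unrelated entries could cancel. This is prevented by drawing both rows as spirals, so that the distance from the origin identifies the position in the row. However, when the channel turns left at one end of an edge and right at the other, the same table would have to spiral inwards for one bend and outwards for the other. We resolve this with two length scales. At every bend one table is much shorter than the other, so the third variable tracks the position in the longer table and can reshape it. A short table cannot be reshaped, so its two bends turn the same way. Consequently $t$ moves back and forth, and passes over short tables that belong to other bends. We make these encounters harmless by alternating between tall and wide drawings of the rows.

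\subsubsection{Completeness for Four or More Agents}

Theorem~\ref{thm:four} establishes Informal Theorem~\ref{inf:four}. We also obtain hardness when additional cuts are allowed (Corollary~\ref{cor:cuts}), and for succinctly described necklaces with three or four colours (Corollary~\ref{cor:necklace}).

\paragraph{Overview of our techniques.} The first and last edges of the channel use the same table, read with opposite signs. This is the antipodal boundary condition of Tucker's lemma, so the construction can also encode a PPA-hard instance. The obstacle is a family of divisions in which this shared table meets a short table that is large enough to cancel it. With three agents, we rule out the cancellation using the simple boundary of a Brouwer instance. With four agents, we split $A$ into two halves that are read by two different cuts. The halves add up inside the channel, whereas in the problematic divisions at most one of them is present.

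\subsection{Related Work and Discussion}

The closest work to ours is that of \citet{DFH22}. We use their PPA membership result, and Lemma~\ref{lem:signed} is an additive version of their idea of making valuations monotone at the cost of one more agent. They also ask about query complexity; our subject here is the computational question. For two additive agents, \citet{BN22} obtain a logarithmic query bound by simulating the moving-knife procedure of \citet{Austin82}. For an unbounded number of agents, PPAD-hardness was first shown by \citet{FFGZ18}, and \citet{LXY26} recently identified $1/3$ as the threshold error for PPA-hardness.

Related results are known for connected \emph{envy-free} cake cutting. \citet{HMR26} prove that finding a crossing of two planar curves, a problem of \citet{ADD16}, is hard for the subclass UEOPL of PPAD, and deduce the same hardness for three non-monotone agents. \citet{MS26} encode such curves in additive valuations and obtain UEOPL-hardness for seven agents; by a separate construction they obtain PPAD-completeness for thirteen. We share with these works the view of a cut as the parameter of a planar curve. The crossing problem corresponds to a sum of \emph{two} univariate functions and is not known to be PPAD-hard. Our reduction relies on the third function in~\eqref{eq:D}. Finally, the use of a strip whose ends are identified with a twist is familiar from the PPA-hardness proofs of \citet{DEFLQX21} and \citet{FG18}.

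\section{Preliminaries}

Throughout, $\norm{\cdot}$ is the maximum norm, $e_1,e_2$ are the unit vectors of $\R^2$, $\one=(1,1)$, and $\odot$ is the coordinatewise product. We write $[x]_a^b=\min\{b,\max\{a,x\}\}$ and $x^+=\max\{x,0\}$.

\subsection{Consensus Halving}

Cuts $c=(c_1,\dots,c_n)$ with $c_1\le\dots\le c_n$ divide an interval $[a,b]$ into $n+1$ pieces, which are assigned alternately to the two shares. Pieces may be empty, so this covers every division with at most $n$ cuts. For a scalar or vector function $G$ on $[a,b]$, let
\[
\Delta_G(c)=\sum_{k=1}^n(-1)^{n-k}G(c_k)-\frac{G(b)-(-1)^nG(a)}{2}.
\]
If $G$ is the cdf of an agent, then $2\Delta_G(c)$ is the difference between her values for the two shares.

\begin{definition}[\CH{} with $n$ additive agents]
Given $\eps>0$ and cdfs $F_1,\dots,F_n$ on $[0,1]$, find cuts $c_1\le\dots\le c_n$ with $2|\Delta_{F_i}(c)|\le\eps$ for all $i$.
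\end{definition}

\subsection{Valuation Representation}

Each $F_i$ is given by a Turing machine, with a polynomial time bound, that evaluates it at rational points. The error $\eps$ and a Lipschitz constant of the cdfs are given in binary. It is promised that the machines compute cdfs with this Lipschitz constant. All instances that we construct satisfy the promise, so our hardness results also hold if violations are accepted as solutions. We use the following upper bounds, which hold even for monotone valuations.

\begin{theorem}[\citealp{DFH22}]\label{thm:known}
\CH{} lies in PPA, and it is solvable in polynomial time for $n\le2$.
\end{theorem}

\subsection{A Planar Search Problem}

Both of our reductions start from the same problem. Let $Q=[-1,1]^2$.

\begin{definition}[\PZ]
We are given a positive integer $L_0$ in binary, and a polynomial-time machine for an $L_0$-Lipschitz map $g:Q\to Q$ with $g(\one)=\one$ and $g(-p)=-g(p)$ for all $p\in\partial Q$. The task is to find $p\in Q$ with $\norm{g(p)}<1$. The instance is \emph{oriented} if $g(p)=p$ for all $p\in\partial Q$.
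\end{definition}

The next lemma follows by interpolation from the theorems of \citet{ABB20} and \citet{CD09}. We give the details in Appendix~\ref{app:source}.

\begin{lemma}\label{lem:source}
\PZ{} is PPA-hard, and it is PPAD-hard on oriented instances.
\end{lemma}

\section{Three Additive Agents}\label{sec:three}

This section proves our main theorem.

\begin{theorem}\label{thm:three}
\CH{} with three additive agents is PPAD-hard. For every rational $\delta\in(0,1]$, this holds even if all densities are piecewise constant with values in $[1-\delta,1+\delta]$.
\end{theorem}

\paragraph{High-level Overview.} We first show that cdfs can be replaced by arbitrary Lipschitz functions, and slice $g$ into rows. We then define three gadgets and analyse them on an edge and at a bend of the channel. Finally, we place the gadgets on the curves $\Phi$ and $A$, and check that every candidate division falls under one of these two analyses. We fix an arbitrary instance $g$ of \PZ. Orientation is used only in Lemma~\ref{lem:one}(c), so the construction will also serve for four agents.

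\subsection{Notation and Preprocessing}

\begin{lemma}[Signed Valuations]\label{lem:signed}
Let $X$ be an interval of length $\Lambda\ge1$ with integer endpoints, and let $G:X\to\R^{n-1}$ be polynomial-time computable and $L_1$-Lipschitz, with $L_1\ge1$. Given rationals $\gamma,\delta\in(0,1]$, we can construct in polynomial time an instance with $n$ agents and piecewise constant densities in $[1-\delta,1+\delta]$, such that every solution $c$, rescaled to $X$, satisfies
\[
|\Delta_{\id}(c)|\le\gamma\qquad\text{and}\qquad\norm{\Delta_G(c)}\le\gamma .
\]
\end{lemma}

\begin{proof}
Let $\widehat G$ be the linear interpolant of $G$ on a uniform grid of mesh at most $\gamma/(2nL_1)$. It is $L_1$-Lipschitz, and $\norm{\Delta_G(c)-\Delta_{\widehat G}(c)}\le\gamma/2$ for all $c$. Put $\eta=\delta/(3L_1)$ and $\eps=\eta\gamma/(3\Lambda)$. Agent $n$ is uniform, and agent $i<n$ has density proportional to $1+\eta\widehat G_i'\in[1-\delta/3,1+\delta/3]$. After normalising and rescaling to $[0,1]$, the densities lie in $[1-\delta,1+\delta]$, and each cdf can be evaluated from a constant number of values of $G$.

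The total mass of an agent before normalisation is at most $2\Lambda$. Hence a solution satisfies $|\Delta_\id|\le\eps\Lambda/2\le\gamma$ and $|\Delta_\id+\eta\Delta_{\widehat G_i}|\le\eps\Lambda$. It follows that $|\Delta_{\widehat G_i}|\le3\eps\Lambda/(2\eta)=\gamma/2$.
\end{proof}

\paragraph{Parameters.} We set
\[
L=3L_0,\qquad M=4L+1,\qquad K=200,\qquad \lambda=\frac1{10^4L},\qquad \mu=\frac{\lambda}{10^4L^2},\qquad L_1=\frac{30L}{\mu}.
\]
All of these numbers have polynomial bit length.

\paragraph{Rows.} A \emph{row} is an $L$-Lipschitz path $\beta:\R\to Q$ with $\beta(\tau)=-\one$ for $\tau\le-1$ and $\beta(\tau)=\one$ for $\tau\ge1$. Two rows $\alpha,\beta$ are \emph{close} if $\norm{\alpha(\tau)-\beta(\tau)}\le1/3$ for all $\tau$. For $\sigma\in\{-1,1\}$ we write
\[
\beta^\sigma(\tau)=\sigma\beta(\sigma\tau).
\]
This is again a row, and if $\alpha,\beta$ are close then so are $\alpha^\sigma,\beta^\sigma$.

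For $s,\tau\in[-1,1]$ let $\pi(s,\tau)=\bigl([3\tau]_{-1}^{1},\,[s]_{3\tau-2}^{3\tau+2}\bigr)$. As $\tau$ increases, this point moves from $-\one$ up the left side of $Q$, across $Q$ at height $s$, and up the right side to $\one$. Define
\[
\beta_j(\tau)=g\bigl(\pi(-1+2j/M,\,[\tau]_{-1}^1)\bigr),\qquad j=0,1,\dots,M.
\]

\begin{lemma}\label{lem:rows}
The paths $\beta_0,\dots,\beta_M$ are rows, consecutive ones are close, and $\beta_0(\tau)=-\beta_M(-\tau)$. If $g$ is oriented, then every value of $\beta_M$ has first coordinate $-1$ or second coordinate $1$.
\end{lemma}

\begin{proof}
The map $\pi$ is $3$-Lipschitz in $\tau$ and $1$-Lipschitz in $s$, and $2L_0/M\le1/3$. Together with $g(\pm\one)=\pm\one$, this gives the first two claims. The path $\pi(1,\cdot)$ runs along the left and top sides of $Q$, and $\pi(-1,\tau)=-\pi(1,-\tau)$. This gives the other two.
\end{proof}

\subsection{The Gadgets}

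A \emph{shape} is a vector $S\in\{10,18\}^2$. For $i\in\{1,2\}$, define a cutoff and two radius functions by
\[
\kappa(u)=[2-|u|]_0^1,\qquad \rho(\tau)=6-[\tau]_{-2}^{2},\qquad
R_i(\theta)=\bigl(6-[\theta]_{-3}^{3}\bigr)\one+8\,[-3-\theta]_0^1\,e_i .
\]
For rows $\alpha,\beta$, our gadgets are the following maps from $\R$ to $\R^2$:
\begin{align*}
B_{S,\beta}(u)&=\kappa(u)\,S\odot\beta(u/\lambda) &&\text{(long table),}\\
C_{S,\beta}(u)&=\kappa(u)\,\bigl(S-\rho(u/\lambda)\one\bigr)\odot\beta(u/\lambda) &&\text{(corrector),}\\
T_{i,\alpha}(v)&=\kappa(v)\,R_i(v/\mu)\odot\alpha(v/\mu) &&\text{(short table).}
\end{align*}
All three vanish outside $(-2,2)$. The long table draws $\beta$ on a rectangle, and subtracting the corrector turns it into the spiral $\kappa(u)\rho(u/\lambda)\beta(u/\lambda)$. The short table draws $\alpha$ as a spiral whose outer end is extended in coordinate $i$, which we call its \emph{exit coordinate}. We will use the following bounds:
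\begin{itemize}
\item Coordinate $k$ of $B_{S,\beta}$ is at most $S_k$ in absolute value, and that of $C_{S,\beta}$ is at most $S_k-4$.
\item The exit coordinate of $T_{i,\alpha}$ is at most $17$ in absolute value, and the other coordinate is at most $9$.
\end{itemize}

Our first lemma says that a long table cannot be cancelled by a vector inside its rectangle.

\begin{lemma}[Edge Lemma]\label{lem:edge}
Let $|u|\le1$ and $\norm{\beta(u/\lambda)}=1$. Let $d\in\R^2$ satisfy $|d_k|\le S_k-1$ for $k=1,2$. Let $\zeta\in\R$, and assume that $|\zeta|\le\lambda$ if $|u|\le\lambda$. Then
\[
\norm{K\zeta e_1+B_{S,\beta}(u)+d}\ge1/2 .
\]
\end{lemma}

\begin{proof}
We have $\kappa(u)=1$. If $|u|>\lambda$, the second coordinate of $B_{S,\beta}(u)$ is $\pm S_2$, and the norm is at least $1$. Otherwise some coordinate $k$ of $B_{S,\beta}(u)$ is $\pm S_k$, and the norm is at least $1-K\lambda\ge1/2$.
\end{proof}

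The second lemma treats a bend, where all three gadgets interact.

\begin{lemma}[Bend Lemma]\label{lem:bend}
Let $\alpha,\beta$ be close rows, and let $S$ be a shape with $S_i=10$. Suppose that $|\min\{u,v\}|\le1/2$ and $\norm{\beta(u/\lambda)}=\norm{\alpha(v/\mu)}=1$. Then the vector
\begin{equation}\label{eq:V}
V=K\min\{u,v\}\,e_1+B_{S,\beta}(u)-C_{S,\beta}(u-v)+T_{i,\alpha}(v)
\end{equation}
satisfies $\norm V>1/(4L)$.
\end{lemma}

\begin{proof}
We omit the subscripts of the gadgets. Note that $u,v\ge-1/2$.

\medskip\noindent\textbf{Case 1: $v\le-4\mu$.} Coordinate $i$ of $T(v)$ is $-17$, and $\min\{u,v\}<0$. Since $S_i=10$, we get $V_i\le10+6-17=-1$.

\medskip\noindent\textbf{Case 2: $v\ge4\mu$.} Here $T(v)=3\kappa(v)\one$. If $u\le1$, apply Lemma~\ref{lem:edge} with $\zeta=\min\{u,v\}$ and $d=T(v)-C(u-v)$. Its hypotheses hold because $|\zeta|\le|u|$ and $|d_k|\le3+S_k-4$. If $u>1$, then $v\le1/2$ and $u-v>1/2>2\lambda$. As $\kappa$ is $1$-Lipschitz,
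\[
V_1=Kv+\kappa(u)S_1-\kappa(u-v)(S_1-4)+3\ge Kv-14v+3\ge3 .
\]

\noindent\textbf{Case 3: $|v|<4\mu$.} Put $\tau=u/\lambda$ and $\theta=v/\mu$, and consider
\[
V'=K\min\{u,0\}\,e_1+W,\qquad\text{where}\quad W=\kappa(u)\rho(\tau)\beta(\tau)+T(v).
\]
The corrector is $(16L/\lambda)$-Lipschitz by Lemma~\ref{lem:lip}, so
\begin{equation}\label{eq:freeze}
\norm{V-V'}\le4\mu\,(K+16L/\lambda)\le\frac1{100L}.
\end{equation}
Moreover, $\norm{T(v)}$ equals $3$ if $\theta\ge3$, equals $6-\theta$ if $|\theta|\le3$, and is at least $9$ if $\theta\le-3$. We distinguish three ranges of $\tau$.
\begin{itemize}
\item Let $\tau\ge2$. Then $V'=4\kappa(u)\one+T(v)$. If $\theta\ge1$, both coordinates of $V'$ are at least $3$. If $\theta<1$, then $\norm{T(v)}\ge5$. In both cases $\norm{V'}\ge1$.

\item Let $\tau\le-2$. Then $\kappa(u)\rho(\tau)\beta(\tau)=-8\cdot\one$. The second coordinate of $T(v)$ is at most $7$ if $\theta\ge-1$, and negative otherwise. Hence $V'_2\le-1$.

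\item Let $|\tau|<2$. Then $W=(6-\tau)\beta(\tau)+T(v)$, and the first summand has norm $6-\tau\in[4,8]$. If $|\theta|\ge3$, comparing the norms of the summands gives $\norm W\ge1$. If $|\theta|<3$, then $T(v)=(6-\theta)\alpha(\theta)$, and the same comparison gives $\norm W\ge|\tau-\theta|$. If in addition $|\tau-\theta|\le1/(3L)$, then $\norm{\alpha(\theta)-\beta(\tau)}\le2/3$, and so
\[
\norm W\ge(12-\tau-\theta)-\tfrac23(6-\theta)\ge6-\tau\ge4 .
\]
Thus $\norm W\ge1/(3L)$ throughout this range, and $\norm{V'}\ge1/(3L)-2K\lambda=1/(3L)-1/(25L)$.
\end{itemize}
Since $1/3-1/25-1/100>1/4$, the claim follows from~\eqref{eq:freeze}.
\end{proof}

\subsection{Description and Running Time of the Construction}

\paragraph{The channel.} Define intervals $I_k=[a_k,b_k]$ for $k=0,\dots,2M$ by $a_0=0$, $a_{k+1}=b_k+10$, and
\[
b_k-a_k=\begin{cases}0&\text{if $k$ is odd,}\\30&\text{if $k$ is even and }k<M,\\10&\text{if $k$ is even and }k>M.\end{cases}
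\]
With $m=20M+10$ and $t_0=5(M+1)$, we have $b_{2M}=2m$ and $a_M=m+t_0$. Let $J=[0,2m]$. Let $\Gamma:J\to\R$ be the continuous function that equals $10k$ on $I_k$ and has slope $1$ elsewhere. The channel is the set of pairs $(y,z)$ with $\Gamma(z)-\Gamma(y)=10M$.

\paragraph{Stages.} For $j=0,\dots,M$, \emph{stage} $j$ is the edge $I_j\times I_{j+M}$ of the channel. Since $M$ is odd, exactly one of these two intervals is a single point. We denote this point by $h_j$ and the other interval by $[p_j,q_j]$. The variable that rests at $h_j$ is $z$ when $j$ is even, and $y$ when $j$ is odd. Put $\sigma_j=(-1)^j$.

During stage $j$, the quantity $t=y-z+m$ moves from $\xi_j$ to $\xi_{j+1}$, where
\begin{equation}\label{eq:xi}
\xi_j=m+\sigma_j(p_j-h_j),\qquad \xi_{j+1}=m+\sigma_j(q_j-h_j).
\end{equation}
These formulas are consistent, because $y$ and $z$ both advance by $10$ between consecutive stages. Explicitly, for $0\le j\le M+1$,
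\[
\xi_j=\begin{cases}-t_0+10j&\text{if $j$ is even,}\\-t_0+10j+20&\text{if $j$ is odd.}\end{cases}
\]
In particular, the points $\xi_j$ are at mutual distance at least $10$, and $\xi_0=-t_0$, $\xi_{M+1}=t_0$. The only one of them greater than $t_0$ is $\xi_M$.

\paragraph{Shapes and exit coordinates.} For $0\le j<M$ and $1\le k\le M$, let
\[
S(j)=\begin{cases}(10,18)&\text{if }j\equiv0\pmod4,\\(18,10)&\text{if }j\equiv2\pmod4,\\(10,10)&\text{if $j$ is odd,}\end{cases}
\qquad
i(k)=\begin{cases}1&\text{if }k\equiv0,1\pmod4,\\2&\text{if }k\equiv2,3\pmod4,\end{cases}
\]
and let $S(M)=S(0)$. The first stages are listed in Table~\ref{tab:stages}. Using $M\equiv1\pmod4$, we read off two properties.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} For $1\le k\le M$, coordinate $i(k)$ of both $S(k-1)$ and $S(k)$ is $10$.
\item\label{P2} If $1\le k\le M$ and $\xi_k$ lies strictly between $\xi_j$ and $\xi_{j+1}$, then $j$ is even and $k\in\{j-1,j+2\}$. Consequently, coordinate $i(k)$ of $S(j)$ is $18$.
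\end{enumerate}

\begin{table}[t]
\centering
\begin{tabular}{l|ccccc}
Stage $j$&0&1&2&3&4\\\hline
Resting variable&$z$&$y$&$z$&$y$&$z$\\
Motion of $t+t_0$&$0\to30$&$30\to20$&$20\to50$&$50\to40$&$40\to70$\\
Shape $S(j)$&$(10,18)$&$(10,10)$&$(18,10)$&$(10,10)$&$(10,18)$\\
Short tables passed&$\xi_2$&none&$\xi_1,\xi_4$&none&$\xi_3,\xi_6$\\
Their exit coordinate&2&&1&&2
\end{tabular}
\caption{The first five stages. Every short table that is passed during a stage fits inside the rectangle of that stage.}\label{tab:stages}
\end{table}

\paragraph{The curves.} We place long tables at the points $h_j$, correctors at the points $p_j,q_j$ other than the endpoints of $J$, and short tables at $\xi_1,\dots,\xi_M$. Formally, $\Phi:J\to\R^2$ and $A:\R\to\R^2$ are given by
\begin{align*}
\Phi(x)&=K\Gamma(x)e_1+\sum_{j=0}^{M-1}\Bigl(B_{S(j),\beta_j^{\sigma_j}}(x-h_j)+C_{S(j),\beta_j^{\sigma_j}}(x-q_j)\Bigr)-\sum_{j=1}^{M}C_{S(j),\beta_j^{-\sigma_j}}(p_j-x),\\
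A(t)&=\sum_{k=1}^{M}\sigma_{k-1}\,T_{i(k),\beta_k^{\sigma_{k-1}}}\bigl(\sigma_{k-1}(\xi_k-t)\bigr).
\end{align*}
Stage $M$ needs no long table of its own. Indeed, $h_M=h_0=a_M$, $S(M)=S(0)$, and $\beta_M^{\sigma_M}=\beta_0$ by Lemma~\ref{lem:rows}. Thus the long table at $h_j$ is $B_{S(j),\beta_j^{\sigma_j}}$ for \emph{all} $j=0,\dots,M$.

Let $H=10KMe_1$, so that $\Phi(0)=0$ and $\Phi(2m)=2H$, and define $D$ on $J^2$ by~\eqref{eq:D}. In each curve, the centres of the gadgets are at mutual distance at least $10$, so their supports are disjoint. Therefore
\begin{equation}\label{eq:amplitude}
\norm{\Phi(x)-K\Gamma(x)e_1}\le18\qquad\text{and}\qquad\norm{A(t)}\le17 .
\end{equation}
The positions of the short tables also give
\begin{equation}\label{eq:support}
A(t)=0\qquad\text{if}\quad t\le-t_0+8,\quad\text{or}\quad|t-t_0|\le8,\quad\text{or}\quad t\ge m .
\end{equation}
Both curves are $L_1$-Lipschitz by Lemma~\ref{lem:lip}. Although the sums have exponentially many terms, at most one gadget is nonzero at any point, and it can be located by integer arithmetic. Hence $\Phi$ and $A$ can be evaluated in polynomial time.

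\paragraph{Witnesses.} We call $x\in J$ a \emph{witness for $\Phi$} if $\norm{\beta_j^{\sigma_j}((x-h_j)/\lambda)}<1$ for some $j$. We call $t$ a \emph{witness for $A$} if $\norm{\beta_k((\xi_k-t)/\mu)}<1$ for some $1\le k\le M$. In these cases $|x-h_j|<\lambda$ or $|t-\xi_k|<\mu$, which identifies the table. A rational witness therefore yields a point $p$ with $\norm{g(p)}<1$ in polynomial time.

\subsection{Correctness of the Reduction}

We begin with the statement that will apply when two cuts lie in $J$.

\begin{proposition}\label{prop:two}
If $y,z\in J$ and $\norm{D(y,z)}\le1/(4L)$, then $y$ or $z$ is a witness for $\Phi$, or $t=y-z+m$ is a witness for $A$.
\end{proposition}

\begin{proof}
Suppose that none of them is a witness. By~\eqref{eq:amplitude},
\[
|\Gamma(z)-\Gamma(y)-10M|\le(1+18+18+17)/K<1/2 .
\]
Let $j$ be an integer nearest to $\Gamma(y)/10$. As $\Gamma(z)\le20M$, we have $0\le j\le M$. Write $(x,x')=(z,y)$ if $j$ is even, and $(x,x')=(y,z)$ if $j$ is odd. Then $x$ is within distance $5.5$ of $h_j$, and $x'$ is within distance $5.5$ of $[p_j,q_j]$. So the only gadget that can be nonzero at $x$ is the long table at $h_j$, and the only gadgets that can be nonzero at $x'$ are the correctors at $p_j$ and $q_j$. Furthermore,
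\[
\sigma_jD=\Phi(x)-\Phi(x')-\sigma_jH+\sigma_jA(t),\qquad t=m+\sigma_j(x'-x).
\]
The terms $\Gamma$ and $H$ contribute $K\zeta e_1$ to $\sigma_jD$, where
\[
\zeta=(x-h_j)-(x'-q_j)^++(p_j-x')^+\qquad\text{and}\qquad|\zeta|<1/2 .
\]

\noindent\textbf{Case 1: $j<M$ and $x'\ge q_j-3$.} Put $u=x-h_j$, $w=x'-q_j$ and $v=u-w$. Then $\zeta=u-w^+=\min\{u,v\}$, and $t=\xi_{j+1}-\sigma_jv$ by~\eqref{eq:xi}. If $w>0$ then $|v|<1/2$, and if $w\le0$ then $|u|<1/2$ and $|v|<3.5$. Hence only the short table at $\xi_{j+1}$ can contribute to $A(t)$. No corrector at $p_j$ contributes, since $x'\ge p_j+7$. It follows that $\sigma_jD$ is the vector~\eqref{eq:V} with
\[
S=S(j),\qquad i=i(j+1),\qquad\beta=\beta_j^{\sigma_j},\qquad\alpha=\beta_{j+1}^{\sigma_j}.
\]
By \ref{P1}, Lemma~\ref{lem:rows} and the absence of witnesses, Lemma~\ref{lem:bend} applies. It gives $\norm D>1/(4L)$, a contradiction.

\medskip\noindent\textbf{Case 2: $j>0$ and $x'\le p_j+3$.} Put $u=h_j-x$, $w=p_j-x'$ and $v=u-w$. Then $-\zeta=\min\{u,v\}$ and $t=\xi_j-\sigma_{j-1}v$. As in Case 1, only the short table at $\xi_j$ and the corrector at $p_j$ can contribute besides the long table. We use the identities $-B_{S,\beta^\sigma}(-u)=B_{S,\beta^{-\sigma}}(u)$ and $-\sigma_j=\sigma_{j-1}$. They show that $-\sigma_jD$ is the vector~\eqref{eq:V} with
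\[
S=S(j),\qquad i=i(j),\qquad\beta=\alpha=\beta_j^{-\sigma_j}.
\]
Again \ref{P1} and Lemma~\ref{lem:bend} give a contradiction.

\medskip\noindent\textbf{Case 3: neither of the above.} Since $p_0=0$ and $q_M=2m$, we have $x'\in[p_j,q_j]$, and all correctors vanish at $x'$. With $u=x-h_j=\zeta$,
\[
\sigma_jD=Kue_1+B_{S(j),\beta_j^{\sigma_j}}(u)+\sigma_jA(t).
\]
By~\eqref{eq:xi}, the point $t$ is within distance $1/2$ of the segment between $\xi_j$ and $\xi_{j+1}$. It is at distance more than $2$ from $\xi_j$ if $j>0$, and from $\xi_{j+1}$ if $j<M$. So only a short table centred strictly between $\xi_j$ and $\xi_{j+1}$ can contribute to $A(t)$. By \ref{P2}, each coordinate $k$ of $A(t)$ is then at most $S(j)_k-1$ in absolute value. Lemma~\ref{lem:edge} gives $\norm D\ge1/2$, a contradiction.
\end{proof}

Next, we treat the situation in which a single cut lies in $J$.

\begin{lemma}\label{lem:one}
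Let $z\in J$.
\begin{enumerate}[label=(\alph*)]
\item If $\norm{\Phi(z)-H}\le50$, then $|z-m-t_0|\le1/2$.
\item If $z$ is not a witness for $\Phi$ and $\norm d\le9$, then $\norm{\Phi(z)-H+d}\ge1/2$.
\item If $g$ is oriented and $t\ge t_0-1$, then $\norm{\Phi(z)-H-A(t)}\ge1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), inequality~\eqref{eq:amplitude} gives $|\Gamma(z)-10M|\le68/K<1/2$, and $I_M$ is the single point $m+t_0$. In (b) and (c) there is nothing to prove unless $\norm{\Phi(z)-H}\le50$. We may thus assume that $u=z-m-t_0$ satisfies $|u|\le1/2$, in which case
\[
\Phi(z)-H=Kue_1+B_{S(0),\beta_0}(u).
\]
Part (b) is now Lemma~\ref{lem:edge}.

For (c), all values of $\beta_0$ have norm $1$ by Lemma~\ref{lem:rows}, so $z$ is not a witness. By (b), we may assume that $\norm{A(t)}>9$. Only the short table at $\xi_M$ can contribute to $A(t)$, and it has $\sigma_{M-1}=1$ and $i(M)=1$. Its norm exceeds $9$ only where its row equals $-\one$. Hence the first coordinate of $A(t)$ is less than $-9$, and the second is at most $9$ in absolute value. By Lemma~\ref{lem:rows},
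\[
H-\Phi(z)+A(t)=-Kue_1+(10,18)\odot\beta_M(-u/\lambda)+A(t).
\]
If the second coordinate of $\beta_M(-u/\lambda)$ is $\pm1$, this vector has norm at least $9$. Otherwise $|u|<\lambda$ and, by Lemma~\ref{lem:rows}, the first coordinate of $\beta_M(-u/\lambda)$ is $-1$. The first coordinate of the vector is then at most $K\lambda-19$.
\end{proof}

We can now complete the reduction.

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Let $g$ be oriented. Let $X=[-40m,2m]$, and for $x\le0$ write $r(x)=x+20m\in[-20m,20m]$. Define
\[
G(x)=\begin{cases}A(r(x))&\text{if }x\le0,\\ \Phi(x)&\text{if }x\ge0.\end{cases}
\]
By~\eqref{eq:support}, both formulas give $G(0)=0$, so $G$ is $L_1$-Lipschitz. Also $G(-40m)=0$ and $G(2m)=2H$. Apply Lemma~\ref{lem:signed} with $n=3$ and $\gamma=1/(16LL_1)$. Every solution $x\le y\le z$ satisfies
\begin{equation}\label{eq:three}
|x-y+z+19m|\le\gamma\qquad\text{and}\qquad\norm{G(x)-G(y)+G(z)-H}\le\gamma .
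\end{equation}
We consider the number of positive cuts. It is not zero, since $\norm H>3\cdot17+1$. It is not three, since then $x-y+z>0$.

Suppose that only $z$ is positive. Then $\norm{\Phi(z)-H}\le35$, so $|z-m-t_0|\le1/2$ by Lemma~\ref{lem:one}(a). The first inequality of~\eqref{eq:three} gives $r(y)-r(x)\ge20m+t_0-1$. Therefore $r(y)\ge t_0-1$ and $r(x)\le-t_0+1$, and $G(x)=0$ by~\eqref{eq:support}. The second inequality of~\eqref{eq:three} now contradicts Lemma~\ref{lem:one}(c).

Hence $x\le0<y$. The first inequality of~\eqref{eq:three} says that $|r(x)-t|\le\gamma$ for $t=y-z+m$, and so
\[
\norm{D(y,z)}\le\gamma+L_1\gamma\le1/(4L).
\]
Proposition~\ref{prop:two} provides a witness, and thus a solution of \PZ. The theorem follows from Lemma~\ref{lem:source}.
\end{proof}

\section{Four or More Additive Agents}

We now drop the assumption that $g$ is oriented. Lemma~\ref{lem:one}(c) is no longer available, but part (b) suffices if a lone cut in $J$ only ever meets \emph{half} of $A$, because $17/2\le9$.

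\begin{theorem}\label{thm:four}
For every fixed $n\ge4$, \CH{} with $n$ additive agents is PPA-complete. For $n=4$ and every rational $\delta\in(0,1]$, this holds even if all densities are piecewise constant with values in $[1-\delta,1+\delta]$.
\end{theorem}

\noindent Membership is Theorem~\ref{thm:known}. We prove hardness for $n=4$ next, and for larger $n$ in Corollary~\ref{cor:cuts}.

\subsection{Four Agents}

\begin{proof}[Proof of Theorem~\ref{thm:four} for $n=4$]
Let $g$ be any instance of \PZ, and let $X$, $r$ and $\gamma$ be as in the proof of Theorem~\ref{thm:three}. Define $G:X\to\R^2$ and $\Psi:X\to\R$ by $G=\Phi$ and $\Psi=0$ on $J$, and by
\[
G(x)=\tfrac12\operatorname{sgn}(r(x))\,A\bigl(2|r(x)|-20m\bigr),\qquad\Psi(x)=20m-|r(x)|\qquad\text{for }x\le0 .
\]
For $x\le0$ we have $\norm{G(x)}\le17/2$, and by~\eqref{eq:support}, $G(x)=0$ unless $9.5m<|r(x)|<10.5m$. The map $(G,\Psi)$ is $L_1$-Lipschitz, and we apply Lemma~\ref{lem:signed} to it. Every solution $c_1\le\dots\le c_4$ satisfies
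\begin{align}
|(c_2-c_1)+(c_4-c_3)-21m|&\le\gamma,\label{eq:len}\\
|\Psi(c_2)-\Psi(c_1)+\Psi(c_4)-\Psi(c_3)|&\le\gamma,\label{eq:psi}\\
\norm{G(c_2)-G(c_1)+G(c_4)-G(c_3)-H}&\le\gamma.\label{eq:data}
\end{align}
Write $r_k=r(c_k)$ for the nonpositive cuts. We again consider the number of positive cuts.

\medskip\noindent\textbf{Zero, three or four positive cuts.} Zero is excluded by~\eqref{eq:data}, and four by~\eqref{eq:len}. If there are three, then~\eqref{eq:psi} places $c_1$ within distance $\gamma$ of $0$ or of $-40m$. The length $(c_2-c_1)+(c_4-c_3)$ is then at most $2m+\gamma$ or at least $40m-\gamma$, contradicting~\eqref{eq:len}.

\medskip\noindent\textbf{Two positive cuts.} Put $(y,z)=(c_3,c_4)$ and $t=y-z+m\in[-m,m]$. Inequalities \eqref{eq:len} and~\eqref{eq:psi} read
\[
|r_2-r_1-20m-t|\le\gamma\qquad\text{and}\qquad\bigl||r_1|-|r_2|\bigr|\le\gamma .
\]
They force $r_1<0<r_2$, and show that $2|r_k|-20m$ is within $2\gamma$ of $t$ for $k=1,2$. Thus $G(c_2)-G(c_1)$ is within $2L_1\gamma$ of $A(t)$. By~\eqref{eq:data}, $\norm{D(y,z)}\le3L_1\gamma\le1/(4L)$, and Proposition~\ref{prop:two} provides a witness.

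\medskip\noindent\textbf{One positive cut.} Put $z=c_4$. By~\eqref{eq:data} and Lemma~\ref{lem:one}(a), $|z-m-t_0|\le1/2$. Inequalities \eqref{eq:len} and~\eqref{eq:psi} give
\begin{equation}\label{eq:lone}
|r_1-r_2+r_3-t_0|\le1\qquad\text{and}\qquad\bigl||r_1|-|r_2|+|r_3|-20m\bigr|\le1 .
\end{equation}
Since $0<t_0<m$, these are incompatible with $r_1\ge0$ and with $r_3\le0$. So $r_1<0<r_3$. We now take the sum and the difference of the two relations in~\eqref{eq:lone}.
\begin{itemize}
\item If $r_2\ge0$, then $2|r_1|-20m$ is within $2$ of $-t_0$, so $G(c_1)=0$ by~\eqref{eq:support}. Also $r_3-r_2\ge10m+t_0/2-1>m$, so at most one of $G(c_2),G(c_3)$ is nonzero.
\item If $r_2<0$, then $2r_3-20m$ is within $2$ of $t_0$, so $G(c_3)=0$ by~\eqref{eq:support}. Also $r_2-r_1\ge10m-t_0/2-1>m$, so at most one of $G(c_1),G(c_2)$ is nonzero.
\end{itemize}
In both cases $d=G(c_2)-G(c_1)-G(c_3)$ has norm at most $17/2$. By~\eqref{eq:data} and Lemma~\ref{lem:one}(b), $z$ is a witness.

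\medskip\noindent Every solution therefore yields a witness, and Lemma~\ref{lem:source} completes the proof.
\end{proof}

\subsection{Additional Cuts and Necklaces}

The next corollary uses the standard device of placing copies of an instance side by side, see \citep{FFGZ18,FHSZ23}.

\begin{corollary}\label{cor:cuts}
For fixed $n\ge3$, \CH{} with $n$ additive agents is PPAD-hard even if $n+\lfloor n/3\rfloor-1$ cuts are allowed. For fixed $n\ge4$, it is PPA-hard even if $n+\lfloor n/4\rfloor-1$ cuts are allowed.
\end{corollary}

\begin{proof}
Let $k\in\{3,4\}$ and $\ell=\lfloor n/k\rfloor$. Place $\ell$ copies of a hard $k$-agent instance, with its error $\eps<1$, on disjoint intervals. Make each of the other $n-k\ell$ agents uniform on a further interval of her own. Each of the latter intervals needs an interior cut. Out of $n+\ell-1$ cuts, at most $(k+1)\ell-1$ remain. Some copy therefore has at most $k$ interior cuts, and the division restricts to a solution of that copy.
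\end{proof}

Finally, consider a necklace with $n$ colours and an even number of beads of each colour. It is \emph{succinctly described} if it is given by a circuit that returns, for every $k$, the number of beads of each colour among the first $k$. The task is to split every colour evenly between two thieves with at most $n$ cuts. The usual discretisation of measures into beads gives the following.

\begin{corollary}\label{cor:necklace}
Splitting a succinctly described necklace is PPAD-hard for three colours and PPA-hard for four.
\end{corollary}

\begin{proof}
Take our hard instance with $n\in\{3,4\}$ and $\delta=1/2$, and let $N=\lceil n/\eps\rceil$. Place beads of colour $i$ at the points $F_i^{-1}((k-\frac12)/(2N))$ for $k=1,\dots,2N$, and order coinciding beads by colour. Each $F_i$ is strictly increasing and piecewise linear on a known grid, so these points can be computed exactly by binary search. Further binary searches give the rank of a bead, and the colour counts of any prefix, in polynomial time.

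Given a fair splitting, put each cut $c_k$ at the position of the last bead before it, or at $0$ if there is none. The number of beads of colour $i$ before this cut differs from $2NF_i(c_k)$ by at most $1/2$. Hence $2|\Delta_{F_i}(c)|\le n/(2N)\le\eps$.
\end{proof}

\section{Conclusion and Future Work}

Additivity does not move the boundary of tractability in consensus halving. As for monotone valuations, the problem is easy for two agents and hard for three. From four additive agents on, it is PPA-complete.

The remaining gap is the exact class for three agents. Our reduction needs an oriented instance only in Lemma~\ref{lem:one}(c), where the shared table meets the last short table at full strength. We do not know whether this can be avoided, or whether the three-agent problem lies in PPAD. It would also be interesting to determine how many cuts make the problem easy, beginning with three agents and four cuts.

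Finally, Proposition~\ref{prop:two} concerns sums of three planar curves and does not otherwise depend on consensus halving. It may be useful for connected envy-free division with additive valuations, where \citet{MS26} prove UEOPL-hardness from seven agents but PPAD-hardness only from thirteen.

\appendix

\section{Proof of Lemma~\ref{lem:source}}\label{app:source}

In both parts, a Boolean circuit labels the grid $\{0,\dots,N\}^2$, where $N\ge2$ is given in binary.

\paragraph{PPA-hardness.} In the two-dimensional Tucker problem, the labels are $\pm1,\pm2$, and antipodal boundary points have opposite labels. The task is to find a grid cell with two opposite labels among its vertices. This problem is PPA-complete \citep{ABB20}.

Identify the labels with the four corners of $Q$, so that opposite labels correspond to opposite corners and the label of $(N,N)$ corresponds to $\one$. Scale the grid to $Q$, and let $g$ be the bilinear interpolant. Then $g$ is $2N$-Lipschitz, odd on $\partial Q$, and $g(\one)=\one$. If a cell has no opposite labels, all of its labels lie on one side of $Q$, so $\norm g=1$ on that cell. Thus any point with $\norm g<1$ lies in a solution cell.

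\paragraph{PPAD-hardness.} In the two-dimensional Brouwer problem there are three colours. The bottom row has the first colour, the rest of the left column has the second, and the rest of the boundary has the third. The task is to find a cell with all three colours. This problem is PPAD-complete \citep{CD09}.

Identify the colours, in this order, with $(0,-1)$, $(-1,0)$ and $(1,1)$. Scale the grid to $Q/2$, and let $f$ be the bilinear interpolant. Every point on a segment between two of these three vectors has norm at least $1/3$. Hence $\norm f\ge1/3$ on each cell that misses a colour. Extend $f$ to $Q$ by
\[
f\bigl((1+\theta)p/2\bigr)=(1-\theta)f(p/2)+\theta p\qquad\text{for }p\in\partial Q,\ \theta\in[0,1].
\]
For each $p\in\partial Q$, the following linear form is at least $1$ at both $p$ and $f(p/2)$:
\begin{itemize}
\item $-x_2$ on the bottom side, $2x_2-x_1$ on the top side, and $2x_1-x_2$ on the right side;
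\item $-x_1-x_2$ on the lower half of the left side, and $-x_1$ on its upper half.
\end{itemize}
It follows that $\norm f\ge1/3$ outside $Q/2$. Let $g=f/\max\{\norm f,1/3\}$. This map is the identity on $\partial Q$, and $\norm g<1$ only in cells with all three colours. Finally, $f$ is $4N$-Lipschitz on $Q/2$ and $(8N+8)$-Lipschitz on the rest of $Q$, and the normalisation is $6$-Lipschitz. So we may take $L_0=100N$.\qed

\section{Lipschitz Bounds}

\begin{lemma}\label{lem:lip}
Every corrector is $(16L/\lambda)$-Lipschitz. The curves $\Phi$ and $A$ are $L_1$-Lipschitz.
\end{lemma}

\begin{proof}
Each coordinate of a gadget is a product of three bounded Lipschitz functions: the cutoff, a radius, and a coordinate of a rescaled row. The cutoff and the row are bounded by $1$, and the radius is bounded by $14$, $18$ and $17$ for $C$, $B$ and $T$, respectively. The product rule gives the Lipschitz constants
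\[
14+\frac{1+14L}{\lambda}\le\frac{16L}{\lambda},\qquad 18+\frac{18L}{\lambda}\le\frac{19L}{\lambda},\qquad 17+\frac{9+17L}{\mu}\le\frac{30L}{\mu}.
\]
The gadgets in each curve have disjoint supports, and $\Gamma$ is $1$-Lipschitz. Hence $A$ is $L_1$-Lipschitz, and $\Phi$ has Lipschitz constant at most $K+19L/\lambda\le L_1$.
\end{proof}

\end{document}
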